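\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{fact}[theo]{Fact}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\X{\mathbb{X}}
\def\P{\mathbb{P}}
\def\E{\mathbb{E}}
\def\e{\varepsilon}
\def\un{\mathbf{1}}
\def\Wu{W^{\uparrow}}
\def\pu{\pi^{\uparrow}}
\def\law{\overset{\mathcal L}{\longrightarrow}}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}

\title[Localization in a multidimensional Brownian potential]
{Localization and maximum local time of a diffusion process in a multidimensional Brownian potential}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Random environment, diffusion in a random potential, localization, maximum local time, fractional Brownian field, log-concavity}

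\begin{document}

\begin{abstract}
We study a diffusion process $X$ on $\R^d$, and its analogue on $\Z^d$, in a potential given by L\'evy's Brownian motion or, more generally, by a fractional Brownian field of index $H\in(0,1)$. For every $d\ge1$ and every $H$, we prove that $X$ is localized at bounded distance from the bottom of a valley. Seen from this point, the potential, the occupation measure and the position converge jointly in law, with no rescaling of space. Consequently the maximum local time divided by $t$ converges in law to a positive variable, and its upper limit is almost surely $1$. We also show that $X(2t)-X(t)$ converges in law, and that the tail of the limit has the exact order $r^{-H}$. The proofs rest on the log-concavity of the law of the potential seen from a particle in equilibrium.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Presentation of the model}

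Fix $d\ge1$ and $H\in(0,1)$. Let $\Omega$ be the space of continuous functions $w:\R^d\to\R$ with $w(0)=0$, with the topology of uniform convergence on compact sets. Our potential is the centred Gaussian element $W$ of $\Omega$ such that
$$
E\big[(W(x)-W(y))^2\big]=|x-y|^{2H},\qquad x,y\in\R^d .
$$
For $H=1/2$ this is L\'evy's Brownian motion with $d$ parameters.

We treat simultaneously two processes $(X(t),\,t\ge0)$, both started from $0$.
\begin{itemize}
\item The \emph{diffusion} has state space $\X=\R^d$ and generator $\frac12e^{W}\operatorname{div}(e^{-W}\nabla)$. It is constructed from its Dirichlet form, see \cite{Tan93,Mat94}.
\item The \emph{random walk} has state space $\X=\Z^d$, and jumps from $x$ to a nearest neighbour $y$ at rate $\frac12e^{(W(x)-W(y))/2}$.
\end{itemize}
Let $\lambda$ be Lebesgue measure in the first case and counting measure in the second. Then $X$ is reversible with respect to
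$$
\pi_W(dx):=e^{-W(x)}\lambda(dx).
$$
Neither process explodes (see Section \ref{sDyn}). We write $P$ for the law of $W$, $P_W$ for the quenched law of $X$ given $W$, and $\P$ for the annealed law, that is, the joint law of $(W,X)$.

For $d=1$ and $H=1/2$, the diffusion is that of Brox \cite{Brox}, the continuous version of Sinai's walk \cite{Sinai}. Reversible walks in multidimensional potentials of this kind were studied by Durrett \cite{Dur}, who showed that recurrence and displacements of order $(\log t)^2$ occur in every dimension. Recurrence of the diffusion is due to Tanaka \cite{Tan93} for $H=1/2$; see Kusuoka, Takahashi and Tamura \cite{KuTT} for fractional fields. Mathieu \cite{Mat94,Mat95} studied the long time behaviour of the multidimensional diffusion through small noise asymptotics. For $d=1$ and self-similar potentials, limit theorems for $X(t)/(\log t)^{1/H}$ are given by Kawazu, Tamura and Tanaka \cite{KTT}.

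\subsection{Localization and maximum local time}

The results just quoted describe the position on the scale $(\log t)^{1/H}$. For one-dimensional potentials with independent increments, much more is true. Golosov \cite{Gol}, for the walk, and Tanaka \cite{Tan94}, for the diffusion, proved that the displacement of the particle from the bottom of a valley converges in law without normalization.

This strong localization governs the local time. We define the \emph{maximum local time} by
$$
L_X^*(t):=\sup_{x\in\R^d}\int_0^t\un_{\{X(s)\in x+[0,1)^d\}}\,ds .
$$
For the walk, this is the time spent at the most visited site. The diffusion has no local time at points when $d\ge2$, and unit cubes play the part of sites.

For Sinai's walk on the half line, Gantert, Peres and Shi \cite{GPS} proved that the recentred occupation measure converges in law to the invariant measure of an ``infinite valley''. They deduced that the maximum local time is of order $t$. Andreoletti and Diel \cite{AD} obtained the corresponding result for the local time of Brox's diffusion. Drifted Brownian potentials are treated by Devulder \cite{Dev} and by Andreoletti, Devulder and V\'echambre \cite{ADV}. Together, \cite{AD,Dev,ADV} give the limit law of the maximum local time on the line for every value of the drift.

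These works use two features of the model: the scale function of $X$, and the Markov property of the potential, which describes $W$ near a minimum. Both are lost when $d\ge2$, and the second is lost when $H\ne1/2$. To our knowledge, in neither case was it known whether the particle is localized at bounded distance, or whether $L_X^*(t)$ is of order $t$. We answer both questions for all $d$ and $H$.

\subsection{Results}

For $w\in\Omega$, $x\in\R^d$ and $r>0$, set
$$
\theta_xw:=w(x+\cdot)-w(x),\qquad S_rw:=r^{-H}w(r\,\cdot).
$$
Both maps preserve $P$. Our first result constructs the infinite valley.

\begin{theo}\label{tValley}
There is a random element $\Wu$ of $\Omega$ with the following property. If $m$ is a measurable function of $W$ which is almost surely a point of local minimum of $W$, then
$$
S_r\theta_mW\law\Wu,\qquad r\to0 .
$$
The field $\Wu$ is nonnegative and $H$-self-similar. Almost surely, $\Wu(x)\ge|x|^{H/2}$ for all large $|x|$.
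\end{theo}

For $d=1$ and $H=1/2$, $\Wu$ is the two-sided three-dimensional Bessel process. For $d=1$ and $H<1/2$, the tangent process at the extremum was recently constructed by M\"onch \cite{Mon}, by means of positive association.

Let $\lambda_\zeta$ be the image of $\lambda$ under $x\mapsto x-\zeta$. Taking $\zeta$ uniform in $[0,1)^d$ and independent of $\Wu$, we define the random probability measure
$$
\pu(dx):=\frac{e^{-\Wu(x)}\lambda_\zeta(dx)}{\int e^{-\Wu}d\lambda_\zeta}.
$$
The shift $\zeta$ matters only for the walk. Given $(\Wu,\zeta)$, let $Y_1,Y_2,\dots$ be independent with law $\pu$.

The \emph{depth} of a point $x$ is the supremum of the $a\ge0$ such that $W\ge W(x)$ on the connected component of $x$ in $\{W<W(x)+a\}$. The points of depth at least $\log t$ form a nonempty locally finite set. Let $b_t$ be the one closest to $X(t)$, ties being broken in any fixed way, and let
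$$
\ell_t:=\frac1t\int_0^t\delta_{X(s)-b_t}\,ds .
$$
Probability measures on $\R^d$ are given the weak topology. Here is our main result.

\begin{theo}\label{tMain}
Let $d\ge1$, $H\in(0,1)$ and $0<a_1<\dots<a_k\le1$. For the diffusion and for the walk, under $\P$ and as $t\to\infty$,
$$
\big(\theta_{b_t}W,\ \ell_t,\ X(a_1t)-b_t,\dots,X(a_kt)-b_t\big)\law\big(\Wu,\ \pu,\ Y_1,\dots,Y_k\big).
$$
The same holds under $\P(\,\cdot\mid A)$, for every event $A$ with $\P(A)>0$.
\end{theo}

The proof also shows that $|b_t|/(\log t)^{1/H}$ is tight in $(0,\infty)$. For the maximum local time we obtain the following.

\begin{theo}\label{tMax}
Under $\P$, as $t\to\infty$,
$$
\frac{L_X^*(t)}t\law\sup_{x\in\R^d}\pu\big(x+[0,1)^d\big)\in(0,1).
$$
Moreover, $\limsup_{t\to\infty}L_X^*(t)/t=1$ $\P$--a.s.
\end{theo}

Localization can also be expressed without any centring, and we find its exact rate.

\begin{theo}\label{tTail}
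Under $\P$, $X(2t)-X(t)\law Y_2-Y_1$ as $t\to\infty$. There are constants $c,C\in(0,\infty)$ such that
$$
c\,r^{-H}\le\P\big(|Y_2-Y_1|>r\big)\le C\,r^{-H},\qquad r\ge1 .
$$
\end{theo}

The exponent does not depend on $d$. It is the one suggested by the droplet heuristics of Fisher and Huse \cite{FH}: energy differences at distance $r$ are of order $r^H$, so a competing minimum at that distance should exist with probability of order $r^{-H}$. Finally, we have a quenched statement.

\begin{cor}\label{cQuenched}
For every $\e>0$ there is $K<\infty$ such that the following holds for large $t$. With $P$-probability at least $1-\e$, there is a union $\mathcal K$ of at most $K$ unit cubes, depending only on $W$ and $t$, such that $P_W(X(t)\in\mathcal K)\ge1-\e$.
\end{cor}

The point $b_t$ is chosen by the trajectory among a tight number of points determined by $W$. In dimension one, the choice itself is asymptotically determined by $W$ \cite{Brox,KTT}. For $d\ge2$ we do not know whether this is so, since a particle that crosses a saddle may have several valleys to descend into. Our proofs do not need the answer, and we make no claim about the convergence of $b_t/(\log t)^{1/H}$.

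\smallskip
The starting point of the proof is that the potential seen from a particle in equilibrium has a log-concave density with respect to $P$. Its fluctuations around its mean are thus no larger than those of $W$. Its mean is the integral of a \emph{positive} kernel against the law of the displacement between two independent particles. If this law put too much mass at distance $r$, the mean potential would be so high there that the mass could not be there. This gives the key estimate, Lemma \ref{lTail}.

The density in question is the inverse exponential functional that Molchan \cite{Mol} used to study persistence, and Aurzada, Buck and Kilian \cite{ABK} used as a penalization. Separate bounds on the mean and on the centred fluctuations of a conditioned field also appear in \cite{Mon}. On the dynamical side, we use the path method of Holley, Kusuoka and Stroock \cite{HKS}, in the spirit of \cite{Mat94}.

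\smallskip
Section \ref{sPrelim} collects preliminaries. Among them is Lemma \ref{lDyn}, on the motion of $X$, whose proof is deferred to Section \ref{sDyn}. Section \ref{sSeen} studies the potential seen from the particle. Theorem \ref{tValley} is proved in Section \ref{sValley}, and the other results in Section \ref{sMain}.

We write $B(x,r)$ for the open Euclidean ball, $B_r:=B(0,r)$, and $\nu[g]:=\int g\,d\nu$. The constants $c,C\in(0,\infty)$ may change from line to line. They depend only on $d$ and $H$ unless otherwise stated.

\section{Some preliminaries}\label{sPrelim}

\subsection{Preliminaries on Gaussian fields}

With $\sigma(d\xi)=c|\xi|^{-d-2H}d\xi$ for a suitable $c$,
\begin{equation}\label{eSpec}
\Cov(W(x),W(y))=\int\big[(1-\cos\xi\cdot x)(1-\cos\xi\cdot y)+\sin(\xi\cdot x)\sin(\xi\cdot y)\big]\sigma(d\xi).
\end{equation}
This covariance equals $\frac12(|x|^{2H}+|y|^{2H}-|x-y|^{2H})$, so
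\begin{equation}\label{eDecor}
|\Cov(W(x),W(y))|\le C|x|^H|y|^H\big(|x|/|y|\big)^{\min(H,1-H)},\qquad0<|x|\le|y|.
\end{equation}

\begin{fact}[Cameron--Martin]\label{fCM}
Let $h$ belong to the Cameron--Martin space of $W$. That is, $h(x)=\Cov(\hat h,W(x))$ for some $\hat h$ in the Gaussian space of $W$, and we put $\|h\|^2:=\Var\hat h$. Then for measurable $F\ge0$,
$$
E[F(W-h)]=E\big[F(W)e^{-\hat h-\|h\|^2/2}\big].
$$
\end{fact}

By \eqref{eSpec} and Fourier inversion, this space contains $g-g(0)$ for every $g\in C_c^\infty(\R^d)$. We fix a smooth $\psi:\R^d\to[0,1]$, equal to $0$ on $B_{1/2}$ and to $1$ outside $B_1$. By scaling,
\begin{equation}\label{eBump}
h_{u,r}:=u\,\psi(\cdot/r)\quad\text{satisfies}\quad\|h_{u,r}\|=Cur^{-H},\qquad u,r>0.
\end{equation}

\begin{fact}\label{fLC}
Let $\eta$ be a centred Gaussian vector in $\R^n$ with covariance matrix $\Sigma$. Let $\Phi>0$ be log-concave with $E\Phi(\eta)<\infty$, and let $\mu$ be the probability with density $\Phi(\eta)/E\Phi(\eta)$.
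\begin{enumerate}
\item[(i)] (Pr\'ekopa \cite{Pre}) For $h\in\R^n$, the function $u\mapsto E\Phi(\eta+uh)$ is log-concave.
\item[(ii)] (Brascamp and Lieb \cite{BL}) For $F$ of class $C^1$, $\Var_\mu F(\eta)\le\sup\langle\nabla F,\Sigma\nabla F\rangle$.
\item[(iii)] (Harg\'e \cite{Har}) For convex $F$, $\mu\big[F(\eta-\mu[\eta])\big]\le EF(\eta)$.
\end{enumerate}
\end{fact}

We apply this fact to weights $\Phi(w)=(\int_Be^{-w-h}d\lambda)^{-1}$, where $B$ is a ball. They are log-concave by H\"older's inequality. When $\X=\R^d$, one first replaces the integral by Riemann sums and then uses dominated convergence. Part (iii) extends to weighted suprema of continuous fields by monotone convergence.

\subsection{Some preliminaries on the potential}

The \emph{radius} of a point $x$ is the supremum of the $r\ge0$ such that $W\ge W(x)$ on $B(x,r)$.

\begin{lemma}\label{lGeneric}
Almost surely:
\begin{enumerate}
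\item[(i)] distinct local minima of $W$ have distinct values;
\item[(ii)] for every $a$, all connected components of $\{W<a\}$ are bounded;
\item[(iii)] $0$ is not a local minimum, and no point has radius $1$ or depth $1$;
\item[(iv)] for every $a>0$, the set of points of depth at least $a$ is locally finite.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Take two disjoint closed balls with rational centres and radii, and $g\in C_c^\infty$ equal to $1$ on the first and to $0$ on the second. For each $w$, the minima of $w+s(g-g(0))$ on the two balls agree for only one value of $s$. By Fubini's theorem and Fact \ref{fCM}, the two minima of $W$ differ a.s. This proves (i). In particular the local minima are countable.

(ii) We use the ergodic argument of \cite{Tan93}. The event $\{\min_{|x|=1}W(x)\ge1\}$ has positive probability, as one sees by adding a large multiple of $\psi$. By \eqref{eDecor}, $S_2$ is mixing. Hence a.s. $\min_{|x|=2^n}W(x)\ge2^{nH}$ for infinitely many $n$.

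(iii) The probability that $x$ is a local minimum does not depend on $x$. By scaling, the probability that some point has radius $a$, or depth $a$, does not depend on $a>0$. Since the local minima are countable, Fubini's theorem shows that these probabilities vanish.

(iv) By uniform continuity, the points of depth at least $a$ in a bounded set all have radius at least some $\eta>0$. By (i), they are $\eta$-separated.
\end{proof}

Let $\Pi=\Pi(W)$ be the set of points of radius at least $1$. This is a stationary point process with $1$-separated points. Local minima exist by (ii), so by scaling its intensity $c_0$ is positive. Let $Q$ be the Palm law of the potential seen from a point of $\Pi$. It is characterized by Campbell's formula
\begin{equation}\label{eCampbell}
E\sum_{m\in\Pi}g(m,\theta_mW)=c_0\iint g(x,w)\,dx\,Q(dw),\qquad g\ge0 .
\end{equation}

The next lemma will separate the choice of a valley from the shape of its bottom.

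\begin{lemma}\label{lDecouple}
Let $\mathcal I$ be generated by the increments of $W$ in $B(z,\delta)$, and $\mathcal O$ by its increments outside $B(z,2\delta)$. Let $(\Delta_N)$ be uniformly bounded $\mathcal I$-measurable variables such that $E[g\Delta_N]\to0$ for every $g\in L^1(P)$. Then $E[g\,T_N\Delta_N]\to0$ for every bounded $g$ and all $\mathcal O$-measurable $T_N$ with values in $[0,1]$.
\end{lemma}

\begin{proof}
Let $\chi$ be smooth, radial and supported in $B_{1/2}$, with $\int\chi\ne0$. After normalizing $\chi$, the density of $\sigma$ is $\int_0^\infty|\hat\chi(s\xi)|^2s^{d+2H-1}ds$. Splitting this integral at $s=\delta$, we can write $W=U-U(0)+V$, where $U$ and $V$ are independent. The field $U$ is stationary, and its covariance vanishes at distances at least $\delta$. Its spectral density is at least $c_\delta(1+|\xi|)^{-d-2H}$, so its Cameron--Martin space contains $C_c^\infty$. The spectral density of $V$ decays faster than any power at infinity, so $V$ is smooth.

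Condition on $V$ and on the values of $U$ outside $B(z,2\delta)$. In $B(z,\delta)$, the law of $U$ is unchanged, and $W$ is $U$ plus a known smooth function, up to a constant. So the conditional law of the family $I$ of increments of $W$ in $B(z,\delta)$ is equivalent to the law of the increments of $U$ there. It is therefore equivalent to the unconditional law of $I$. It follows that the conditional law of $I$ given $\mathcal O$ has a density with respect to the law of $I$.

Hence, for almost every value of the outer increments, $E[g\Delta_N\mid\mathcal O]$ is the integral of $\Delta_N$ against an integrable function of $I$ that does not depend on $N$. It thus tends to $0$, and dominated convergence ends the proof.
\end{proof}

\subsection{Some preliminaries on the process}

We often realize the potential as
\begin{equation}\label{eCoupling}
W=S_{1/N}w=N^Hw(\cdot/N),
\end{equation}
where $w$ has law $P$ and stays fixed while $N\to\infty$. For a bounded open set $O$ and $m\in O$, let $\pi_N(m,O)$ be the image of $\pi_W(\,\cdot\mid NO)$ under $y\mapsto y-Nm$. If $m$ is the only minimizer of $w$ on $\overline O$, then by continuity of $w$,
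\begin{equation}\label{eLaplace}
\pi_W\big(NB(m,\eta)\mid NO\big)\to1\qquad\text{for every }\eta>0.
\end{equation}
So different choices of such a set $O$ change $\pi_N(m,O)$ only by $o(1)$ in total variation.

\begin{lemma}\label{lDyn}
Let $w$ have the properties listed in Lemma \ref{lGeneric}. Let $W$ be given by \eqref{eCoupling} with $N=(\log t)^{1/H}$. Let $m_1,\dots,m_n$ be the points of depth at least $1$, for $w$, in the component of $0$ in $\{w<3\}$. Then there are a rational $\delta>0$ and $z_1,\dots,z_n\in\mathbb Q^d$ with the following properties.

The closed balls $O_i:=\overline B(z_i,3\delta)$ are disjoint and do not contain $0$. The point $m_i$ lies in $B(z_i,\delta)$ and is the only minimizer of $w$ on $O_i$. Let $\tau$ be the hitting time of $\bigcup_iNO_i$ by $X$, let $J$ be the index of the ball which is hit, and let $\pi_{N,i}:=\pi_N(m_i,B(z_i,\delta))$. Then as $t\to\infty$, for bounded measurable $g,g_1,\dots,g_k$ and $0<a_1<\dots<a_k\le1$:
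\begin{enumerate}
\item[(i)] $P_W(\tau<\infty,\ b_t=Nm_J)\to1$;
\item[(ii)] $\ell_t[g]-\pi_{N,J}[g]\to0$ in $P_W$-probability;
\item[(iii)] $E_W\big[\prod_jg_j(X(a_jt)-b_t)\,\big|\,X(s),\,s\le\tau\big]-\prod_j\pi_{N,J}[g_j]\to0$ in $P_W$-probability.
\end{enumerate}
\end{lemma}

This lemma confines the particle only to a region of size $o(N)$. The main task is to show that the measures $\pi_{N,i}$ live on the scale $1$ and converge in law.

\section{The potential seen from the particle}\label{sSeen}

For $N\ge1$ and $w\in\Omega$, let
$$
Z_N(w):=\int_{B_N}e^{-w}d\lambda,\qquad G_N(dx)=G_N^w(dx):=\frac{\un_{B_N}(x)e^{-w(x)}}{Z_N(w)}\lambda(dx).
$$
The density of $G_N$ at the origin is $1/Z_N$. We define
$$
\gamma_N:=E[1/Z_N(W)],\qquad\mu_N(dw):=\frac{P(dw)}{\gamma_NZ_N(w)},\qquad f_N:=\int G_N^w\,\mu_N(dw).
$$
One may think of $\mu_N$ as the law of the potential given that a particle in equilibrium sits at $0$, and of $f_N$ as the law of a second particle. The probability measure $f_N$ is invariant under $x\mapsto-x$.

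We have $Z_N(W+h)=Z_N(W)G_N[e^{-h}]$, so the derivative of $-\log Z_N$ in the direction $h$ is $G_N[h]$. Gaussian integration by parts then gives, for every centred variable $\eta$ jointly Gaussian with $W$,
\begin{equation}\label{eIBP}
\mu_N[\eta]=\int\Cov(\eta,W(x))f_N(dx).
\end{equation}
Next, let $h$ be continuous, or a multiple of the indicator of an annulus. By Fact \ref{fLC}(i), the function $u\mapsto\log E[1/Z_N(W+uh)]$ lies below its tangent at $0$. That is,
\begin{equation}\label{eTangent}
E[1/Z_N(W+h)]\le\gamma_N\exp(f_N[h]).
\end{equation}

Let $\overline W_N(y):=\mu_N[W(y)]$. By \eqref{eSpec}, \eqref{eIBP} and the symmetry of $f_N$,
\begin{equation}\label{eMean}
\overline W_N(y)=\int\Gamma(x,y)f_N(dx),\qquad\Gamma(x,y):=\int(1-\cos\xi\cdot x)(1-\cos\xi\cdot y)\,\sigma(d\xi).
\end{equation}
Since $2\int(1-\cos\xi\cdot x)\sigma(d\xi)=|x|^{2H}$, we have
\begin{equation}\label{eGammaUp}
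0\le\Gamma(x,y)\le\min(|x|,|y|)^{2H}.
\end{equation}
Moreover, by concavity of $s\mapsto s^H$,
$$
2\Gamma(x,y)=|x|^{2H}+|y|^{2H}-\frac{|x-y|^{2H}+|x+y|^{2H}}2\ge|x|^{2H}+|y|^{2H}-(|x|^2+|y|^2)^H .
$$
The right side increases with $|x|$ and with $|y|$. Hence
\begin{equation}\label{eGammaLow}
\Gamma(x,y)\ge(1-2^{H-1})\,r^{2H}\qquad\text{if }|x|\ge r\text{ and }|y|\ge r.
\end{equation}

\subsection{The key estimate}

\begin{lemma}\label{lTail}
For all $N\ge1$ and $r>0$, we have $f_N(|x|\ge r)\le Cr^{-H}$.
\end{lemma}

\begin{proof}
We may assume $r\ge1$. Let $A:=\{r\le|x|\le2r\}$ and $a:=r^Hf_N(A)$. By summation over dyadic annuli, it is enough to bound $a$ by a constant.

By \eqref{eMean}--\eqref{eGammaLow}, $\overline W_N\ge c\,a\,r^H$ on $A$, and $\overline W_N\le1$ on $B_1$. By Fact \ref{fLC}(iii),
$$
\mu_N\Big[\sup_{|y|\le2r}|W(y)-\overline W_N(y)|\Big]\le E\sup_{|y|\le2r}|W(y)|=Cr^H.
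$$
By Markov's inequality, with $\mu_N$-probability at least $1/2$ we therefore have
$$
G_N(A)\le\frac{\lambda(A)}{\lambda(B_1)}\exp\big(-c\,a\,r^H+1+Cr^H\big)\le\exp\big((C_1-ca)r^H\big),
$$
for a constant $C_1$. Suppose that $a\ge(C_1+1)/c$. Then $G_N(A)\le e^{-r^H}$ with $\mu_N$-probability at least $1/2$. Applying \eqref{eTangent} to $h=-r^H\un_A$, we get
$$
e^{-a}\ge\mu_N\Big[\frac1{G_N[e^{-h}]}\Big]\ge\mu_N\Big[\frac1{1+e^{r^H}G_N(A)}\Big]\ge\frac14 .
$$
In all cases, $a\le\max\{(C_1+1)/c,\ \log4\}$.
\end{proof}

It follows that
\begin{equation}\label{eFourier}
0\le k_N(\xi):=\int(1-\cos\xi\cdot x)f_N(dx)\le\int\min(2,|\xi|^2|x|^2)f_N(dx)\le C|\xi|^H.
\end{equation}

\begin{lemma}\label{lConseq}
The following hold uniformly in $N\ge1$.
\begin{enumerate}
\item[(i)] For $p\ge1$ and $x,y\in\R^d$, $\mu_N\big[|W(x)-W(y)|^p\big]\le C_p|x-y|^{pH}$.
\item[(ii)] $\mu_N(Z_N>K)\to0$ as $K\to\infty$.
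\item[(iii)] For $u,r>0$, $\mu_N\big(G_N(|x|\ge r)\ge2e^{-u}\big)\le Cur^{-H}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By \eqref{eMean}, $\overline W_N(y)=\int(1-\cos\xi\cdot y)k_N(\xi)\sigma(d\xi)$. So by \eqref{eFourier},
$$
|\overline W_N(x)-\overline W_N(y)|\le C\int\min(1,|\xi||x-y|)\,|\xi|^{-d-H}d\xi\le C|x-y|^H.
$$
The centred part is bounded by Fact \ref{fLC}(iii).

(ii) We have $Z_N\le G_N(B_r)^{-1}\int_{B_r}e^{-W}d\lambda$. By Lemma \ref{lTail}, $\mu_N(G_N(B_r)<1/2)\le Cr^{-H}$. For fixed $r$, the integral is tight by (i) and Kolmogorov's criterion.

(iii) We may assume $u\le r^H$. Let $h=h_{u,r}$. By \eqref{eIBP} and Lemma \ref{lTail},
\begin{equation}\label{eHat}
0\le\mu_N[\hat h]=f_N[h]\le Cur^{-H}.
\end{equation}
This bound is valid for all $u,r>0$. Fact \ref{fCM}, Jensen's inequality and \eqref{eBump} now give
$$
\mu_N\Big[\frac1{G_N[e^h]}\Big]=\frac{E[1/Z_N(W-h)]}{\gamma_N}=\mu_N\big[e^{-\hat h-\|h\|^2/2}\big]\ge1-Cur^{-H}.
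$$
The variable $1/G_N[e^h]$ is at most $1$, and it is at most $1/2$ on the event in (iii).
\end{proof}

\subsection{Passing to the Palm law}

\begin{lemma}\label{lPalm}
As $N\to\infty$, we have $N^d\gamma_N\to c_0$, and the law of $S_NW$ under $\mu_N$ converges weakly to $Q$. Moreover,
\begin{equation}\label{eGap}
Q\Big(\inf_{r<|x|<1}w(x)<v\Big)\le Cvr^{-H},\qquad0<r<1,\ v>0 .
\end{equation}
\end{lemma}

\begin{proof}
We use \eqref{eCoupling}. Let $M_N$ be the image under $y\mapsto y/N$ of the measure
$$
\frac{\lambda(dy)}{Z_N(\theta_yW)}=\frac{\pi_W(dy)}{\pi_W(B(y,N))}.
$$
Let $g\ge0$ be continuous with compact support and integral $1$. By stationarity, for bounded measurable $F$,
\begin{equation}\label{eTransport}
\gamma_N\,\mu_N[F]\int g(y/N)\lambda(dy)=E\int g(x)F(\theta_{Nx}W)M_N(dx).
\end{equation}
Sets of diameter less than $1$ have $M_N$-mass at most $1$.

We claim that a.s. $M_N\to\sum_{m\in\Pi(w)}\delta_m$ vaguely. If $x\notin\Pi(w)$, some point at distance less than $1$ from $x$ has a smaller value of $w$. A neighbourhood of $x$ then has $M_N$-mass tending to $0$. If $m\in\Pi(w)$, then by Lemma \ref{lGeneric}, $m$ is the only minimizer of $w$ on $\overline B(m,1+\eta)$ for small $\eta>0$. So by \eqref{eLaplace},
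\begin{equation}\label{eAtom}
1\ge M_N(B(m,\eta))\ge\pi_W\big(NB(m,\eta)\mid NB(m,1+\eta)\big)\to1 .
\end{equation}
This proves the claim.

Now take $F=\phi\circ S_N$ with $\phi$ bounded and continuous, so that $F(\theta_{Nx}W)=\phi(\theta_xw)$. By dominated convergence and \eqref{eCampbell}, the right side of \eqref{eTransport} tends to $c_0Q[\phi]$. As $\int g(y/N)\lambda(dy)\sim N^d$, the first two assertions follow.

By Lemma \ref{lConseq}(ii) and Skorokhod's representation theorem, we can realize the laws $\mu_N$, for integer $N$, so that a.s. $S_NW\to w'$ and $N^{-H}\log^+Z_N\to0$, where $w'$ has law $Q$. If $\inf_{r<|x|<1}w'(x)<v$, then $G_N(|x|\ge rN)\ge2e^{-vN^H}$ for all large $N$. Thus \eqref{eGap} follows from Lemma \ref{lConseq}(iii) and Fatou's lemma.
\end{proof}

Since $\gamma_N$ is positive and nonincreasing, we have in particular
\begin{equation}\label{eNorm}
cN^{-d}\le\gamma_N\le CN^{-d},\qquad N\ge1.
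\end{equation}

\section{Proof of Theorem \ref{tValley}}\label{sValley}

The bounds of Lemma \ref{lConseq}(i) pass to $Q$ and are invariant under scaling. So the laws of $S_rw$ under $Q$, $r>0$, are tight in $\Omega$. We must show that they have only one limit point as $r\to0$. We do this by proving that $\mu_N$ and $\mu_{N'}$ differ by a bounded amount when all scales below $N$ are taken together, however large $N'$ is.

\subsection{A comparison lemma}

Since $Q$ does not depend on $\X$, we take $\X=\Z^d$ in this subsection. Call $\phi:\Omega\to\R$ a \emph{test function} if it is a bounded $C^1$ function, with bounded gradient, of finitely many values $w(x_1),\dots,w(x_p)$. Call a sequence $(r_j)_{j\ge1}$ in $(0,1]$ \emph{lacunary} if $r_{j+1}\le r_j/2$ for all $j$ and $r_1\max_i|x_i|\le1$.

\begin{lemma}\label{lCompare}
Let $\phi$ be a test function, let $(r_j)$ be lacunary, and let $(\alpha_j)$ be finitely supported with $\sum\alpha_j^2\le1$. For an integer $N\ge1$, put $F(w):=\sum_j\alpha_j\phi(S_{Nr_j}w)$. Then for all real $N'\ge N$,
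$$
\Var_{\mu_{N'}}F\le C,\qquad\big|\mu_{N'}[F]-\mu_N[F]\big|\le C,
$$
where $C$ depends only on $d$, $H$ and $\phi$.
\end{lemma}

\begin{proof}
Write $W=U+V$, where $U$ and $V$ are independent and have the covariance \eqref{eSpec} with $\sigma$ restricted to $\{|\xi|>1/N\}$ and to $\{|\xi|\le1/N\}$ respectively. We regard $\mu_{N'}$ as a law for the pair $(U,V)$.

\smallskip
\emph{Step 1: variances.} By \eqref{eDecor}, the covariance of $S_{Nr_j}W(x_i)$ and $S_{Nr_{j'}}W(x_{i'})$ is at most $C2^{-|j-j'|\min(H,1-H)}$ in absolute value. So the covariance matrix of these variables has operator norm at most $C$. The corresponding matrix for $U$ is smaller as a quadratic form. By Fact \ref{fLC}(ii), $F(W)$ and $F(U)$ have variance at most $C$ under every probability with a log-concave density. This gives the first assertion.

\smallskip
\emph{Step 2: a good event.} Let $\rho(x):=(1+|x|)^{H/2}$, and set
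$$
U^*:=\sup_{x\in N\Z^d}\frac{|U(x)|}{N^H\rho(x/N)},\qquad V^*:=\sup_{0<|x|\le N}\frac{|V(x)|}{N^{H-1}|x|}.
$$
Under $P$, the laws of $U^*$ and $V^*$ do not depend on $N$. They have finite means, because $U$ has bounded variance and $V$ is smooth. By \eqref{eIBP} and \eqref{eFourier},
\begin{align*}
|\mu_{N'}[U(y)]|&\le C\int_{|\xi|>1/N}|\xi|^{-d-H}d\xi\le CN^H,\\
|\mu_{N'}[V(y)]|&\le C|y|\int_{|\xi|\le1/N}|\xi|^{1-d-H}d\xi\le CN^{H-1}|y|.
\end{align*}
With Fact \ref{fLC}(iii), this gives $\mu_{N'}[U^*+V^*]\le C$. In particular,
\begin{equation}\label{eFU}
\mu_{N'}\big[|F(W)-F(U)|\big]\le C\mu_{N'}[V^*]\sum_jr_j^{1-H}\le C.
\end{equation}
Using also Lemma \ref{lConseq}(ii), we fix a constant $K$ such that $P(U^*\le K)\ge1/2$, $P(V^*\le K)\ge1/2$ and $\mu_{N'}(\mathcal G)\ge1/2$, where
$$
\mathcal G:=\{U^*\le K,\ V^*\le K,\ Z_{N'}(W)\le e^K\}.
$$

\emph{Step 3: domination of the law of $U$.} Let $h(x):=KN^{H-1}|x|$ and $\gamma^*:=E[1/Z_N(U+h)]$. Let $\nu$ be the law of $U$ weighted by $1/(\gamma^*Z_N(U+h))$. It does not depend on $N'$. We claim that
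\begin{equation}\label{eDom}
\mu_{N'}(\mathcal G\cap\{U\in\cdot\})\le C\nu(\cdot).
\end{equation}
On $\mathcal G$ we have $W\le U+h$ on $B_N$, hence $Z_{N'}(W)\ge Z_N(U+h)$. On $\mathcal G$ we also have $W\ge-K$ on $\Z^d\cap B_{N'}$. So $\mathcal G$ is contained in
$$
\mathcal V:=\big\{V(x)\ge-2KN^H\rho(x/N)\text{ for all }x\in N\Z^d\cap B_{N'}\big\}.
$$
Since $U$ and $V$ are independent under $P$,
\begin{equation}\label{eDom2}
\mu_{N'}(\mathcal G\cap\{U\in\cdot\})\le\frac{\gamma^*P(\mathcal V)}{\gamma_{N'}}\,\nu(\cdot).
\end{equation}

We bound $\gamma^*$ first. If $V^*\le K$, then $U+h\le W+2h$ on $B_N$. Since $H<1$, Lemma \ref{lTail} gives $f_N[h]\le C$. By independence, \eqref{eTangent} and \eqref{eNorm},
$$
\gamma^*\le2E[1/Z_N(W+2h)]\le2\gamma_Ne^{2f_N[h]}\le CN^{-d}.
$$
Next, let $R:=N'/N$. Intersecting $\mathcal V$ with the independent event $\{U^*\le K\}$ and rescaling by $N$, we get
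$$
P(\mathcal V)\le2P\big(W\ge-3K\rho\text{ on }\Z^d\cap B_R\big).
$$
On the last event, $Z_R(W+4K\rho)\le\sum_{x\in\Z^d}e^{-K\rho(x)}=C$. Lemma \ref{lTail} gives $f_R[\rho]\le C$. So, again by \eqref{eTangent} and \eqref{eNorm},
$$
P(\mathcal V)\le CE[1/Z_R(W+4K\rho)]\le C\gamma_R\le C(N/N')^d.
$$
As $\gamma_{N'}\ge c(N')^{-d}$, \eqref{eDom2} yields \eqref{eDom}.

\smallskip
\emph{Step 4: conclusion.} Let $\bar F:=\mu_{N'}[F(U)\mid\mathcal G]$. By Jensen's inequality, \eqref{eDom} and Step 1,
$$
\big(\bar F-\mu_{N'}[F(U)]\big)^2\le2\Var_{\mu_{N'}}F(U)\le C,\qquad\big(\bar F-\nu[F]\big)^2\le C\Var_\nu F\le C.
$$
With \eqref{eFU}, this gives $|\mu_{N'}[F(W)]-\nu[F]|\le C$. The same bound holds for $N'=N$, and the lemma follows.
\end{proof}

\subsection{Construction of the infinite valley}

Fix a test function $\phi$, and put $a(r):=Q[\phi\circ S_r]$. In Lemma \ref{lCompare}, take $N'=RN$ and let $N\to\infty$. By Lemma \ref{lPalm}, $\mu_{RN}[\phi\circ S_{Nr}]\to a(r/R)$. Optimizing over $(\alpha_j)$, we get
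\begin{equation}\label{eSquare}
\sum_{j\ge1}\big(a(r_j/R)-a(r_j)\big)^2\le C
\end{equation}
for every $R\ge1$ and every lacunary sequence.

Every sequence tending to $0$ has a lacunary subsequence. So \eqref{eSquare} first shows that $a(r/R)-a(r)\to0$ as $r\to0$, for each fixed $R$. Choose $s_n\to0$ such that $a(s_n)$ converges, say to $a_0$. Then $a(r_js_n)\to a_0$ for each $j$. Taking $R=1/s_n$ in \eqref{eSquare} and using Fatou's lemma, we obtain $\sum_j(a_0-a(r_j))^2\le C$ for every lacunary sequence. Hence $a(r)\to a_0$ as $r\to0$.

Together with tightness, this shows that under $Q$, $S_rw$ converges in law in $\Omega$ as $r\to0$. We define $\Wu$ to have the limit law. It is nonnegative, and $H$-self-similar since $S_rS_{r'}=S_{rr'}$.

The convergence is stable under changes of density. Indeed, the variance bound of Lemma \ref{lCompare} gives in the limit $\Var_Q\big(\sum_j\alpha_j\phi\circ S_{r_j}\big)\le C$. By duality, $\sum_j\Cov_Q(g,\phi\circ S_{r_j})^2<\infty$ for every $g\in L^2(Q)$. So $\Cov_Q(g,\phi\circ S_r)\to0$ as $r\to0$, and by density this extends to $g\in L^1(Q)$. Tightness is inherited by absolutely continuous laws. Therefore
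\begin{equation}\label{eMixing}
S_rw\law\Wu\quad\text{as }r\to0,\quad\text{under every probability }Q'\ll Q.
\end{equation}

Finally, we rescale \eqref{eGap} and sum over dyadic annuli. This gives, for all $N>r\ge1$,
\begin{equation}\label{eGrowth}
Q\big(S_{1/N}w(x)<|x|^{H/2}\text{ for some }x\text{ with }r<|x|<N\big)\le Cr^{-H/2}.
\end{equation}
The set of $w$ such that $w(x)<|x|^{H/2}$ at some point of a given annulus is open in $\Omega$. So the same bound holds for $\Wu$ on $\{|x|>r\}$. This proves the growth assertion of Theorem \ref{tValley}.

\subsection{The potential seen from a local minimum}

The following proposition completes the proof of Theorem \ref{tValley}, since $\theta_{Nm}W=S_{1/N}\theta_mw$ under \eqref{eCoupling}.

\begin{prop}\label{pZoom}
Let $w$ have a law $P'\ll P$, and let $W$ be given by \eqref{eCoupling}. Let a point $m$ and an open ball $O\ni m$ depend measurably on $w$. Assume that $m$ is a.s. the only minimizer of $w$ on $\overline O$. Then as $N\to\infty$,
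$$
\big(\theta_{Nm}W,\ \pi_N(m,O)\big)\law(\Wu,\pu).
$$
\end{prop}

\begin{proof}
The radius of $m$ is positive, so it suffices to argue conditionally on its being larger than some $\eta>0$. Replacing $(w,m,O,N)$ by $(S_\eta w,m/\eta,O/\eta,\eta N)$, we may assume that it is larger than $1$. By \eqref{eLaplace}, we may then take $O=B(m,1)$.

By \eqref{eCampbell}, the law of $(m,\theta_mw)$ has a density with respect to $dx\otimes Q$. This density is an $L^1$-limit of finite linear combinations of products $g_1(x)g_2(w)$ of probability densities. Under $g_1(x)dx$, the point $Nx$ modulo $\Z^d$ is asymptotically uniform, by the Riemann--Lebesgue lemma. Together with \eqref{eMixing}, this gives
$$
\big(\theta_{Nm}W,\ Nm\bmod\Z^d\big)\law(\Wu,\zeta).
$$
The map $(w,\zeta)\mapsto e^{-w}\lambda_\zeta$ is continuous for the vague topology, and $\pi_N(m,O)$ is proportional to $\un_{B_N}e^{-\theta_{Nm}W}\lambda_{Nm}$. It remains to control the mass of the latter measure outside $B_r$. By \eqref{eGrowth} and absolute continuity, with probability tending to $1$ as $r\to\infty$, uniformly in $N$, this mass is at most $\sup_\zeta\int_{|x|\ge r}e^{-|x|^{H/2}}\lambda_\zeta(dx)$. This bound tends to $0$ as $r\to\infty$.
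\end{proof}

\section{Proof of Theorems \ref{tMain} to \ref{tTail} and Corollary \ref{cQuenched}}\label{sMain}

\subsection{Proof of Theorem \ref{tMain}}

It is enough to consider the variables
$$
\Psi_t:=F\big(\theta_{b_t}W,\ell_t[g_1'],\dots,\ell_t[g_p']\big)\prod_{j=1}^kg_j(X(a_jt)-b_t),
$$
where the $g_j$ and $g_j'$ are bounded and continuous, and $F$ is bounded, Lipschitz, and depends on its first argument only through the restriction to a ball $B_R$. Put
$$
\Psi(w,\nu):=F\big(w,\nu[g_1'],\dots,\nu[g_p']\big)\prod_j\nu[g_j],\qquad\Psi_\infty:=\E\Psi(\Wu,\pu).
$$
We must show that $\E[\un_A(\Psi_t-\Psi_\infty)]\to0$ for every event $A$. By approximation, we may assume that $A$ depends only on $W$ in a fixed ball and on the trajectory up to its exit from that ball.

We use \eqref{eCoupling} with $N=(\log t)^{1/H}$. The data $(n,\delta,z_1,\dots,z_n)$ of Lemma \ref{lDyn} take countably many values, and we choose them measurably in $w$. By dominated convergence, it suffices to work on an event $\Omega'$, depending on $w$, on which they are constant. For this deterministic family of balls, let
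$$
T_{N,i}:=P_W(A,\ \tau<\infty,\ J=i).
$$
Lemma \ref{lDyn} shows that for a.e. $w\in\Omega'$,
\begin{equation}\label{eDecomp}
E_W\big[\un_A(\Psi_t-\Psi_\infty)\big]=\sum_{i=1}^nT_{N,i}\big(\Psi(\theta_{Nm_i}W,\pi_{N,i})-\Psi_\infty\big)+o(1).
\end{equation}

Fix $i$, and let $\mathcal I$ and $\mathcal O$ be the $\sigma$-fields of Lemma \ref{lDecouple} for $w$ and the ball $B(z_i,\delta)$. Before time $\tau$ the process stays outside $NO_i$, and $0\notin O_i$. So $T_{N,i}$ is $\mathcal O$-measurable for large $N$. Let $m$ be the a.s. unique minimizer of $w$ on $\overline B(z_i,\delta)$; uniqueness follows from the argument for Lemma \ref{lGeneric}(i), with the two balls intersected with $\overline B(z_i,\delta)$. Set
$$
\Delta_N:=\un_{\{|m-z_i|<\delta-R/N\}}\Big(\Psi\big(\theta_{Nm}W,\pi_N(m,B(z_i,\delta))\big)-\Psi_\infty\Big).
$$
These variables are $\mathcal I$-measurable and uniformly bounded. By Proposition \ref{pZoom}, $E[g\Delta_N]\to0$ for every $g\in L^1(P)$. On $\Omega'$ we have $m=m_i$, and the $i$-th term of \eqref{eDecomp} equals $T_{N,i}\Delta_N$ for large $N$. By Lemma \ref{lDecouple}, $E[\un_{\Omega'}T_{N,i}\Delta_N]\to0$. Summing over $i$ proves the theorem. \qed

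\subsection{Proof of Corollary \ref{cQuenched}}

By Lemma \ref{lDyn}(i) and Theorem \ref{tMain}, we can choose $r$ such that for large $t$,
$$
\P\Big(X(t)\notin\bigcup_{i\le n}B(Nm_i,r)\Big)\le\e^2/2 .
$$
By Markov's inequality, the quenched probability of this event exceeds $\e$ with $P$-probability at most $\e/2$. The points $Nm_i$ depend only on $W$ and $t$. Their number $n$ is finite, and its law does not depend on $t$. The corollary follows. \qed

\subsection{Proof of Theorem \ref{tMax}}

Let $\Theta(\nu):=\sup_x\nu(x+[0,1)^d)$, so that $L_X^*(t)/t=\Theta(\ell_t)$. The functional $\Theta$ is continuous at every absolutely continuous $\nu$, since weak convergence to such a measure implies uniform convergence of distribution functions. On measures carried by a translate of $\Z^d$, it coincides with the continuous functional $\sup_x\int(1-2|y-x|)^+\nu(dy)$. In both cases Theorem \ref{tMain} gives $L_X^*(t)/t\law\Theta(\pu)$. The limit lies in $(0,1)$, as $\pu$ is a probability measure with unbounded support.

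We next show that
\begin{equation}\label{eSupport}
\P\big(\Theta(\pu)>1-\e\big)>0\qquad\text{for every }\e>0.
\end{equation}
Fix $u>0$ and let $h_0:=h_{u,1/4}$. For $s>0$ put $h:=S_{1/s}h_0=h_{us^H,s/4}$. By \eqref{eBump}, \eqref{eHat} and Fact \ref{fLC}(ii), $\|h\|^2$ and $\mu_N[\hat h^2]$ are bounded by a constant $C_u$, uniformly in $s$ and $N$. As $h\ge0$, we have $Z_N(W+h)\le Z_N(W)$. So Fact \ref{fCM} gives, for continuous $\phi:\Omega\to[0,1]$ and $K>0$,
\begin{align*}
\mu_N[\phi(S_sW)]&\ge\mu_N\big[\phi(S_sW+h_0)e^{-\hat h-\|h\|^2/2}\big]\\
&\ge e^{-K-C_u}\big(\mu_N[\phi(S_sW+h_0)]-C_uK^{-2}\big).
\end{align*}
Take $s=rN$, and let $N\to\infty$ and then $r\to0$. We obtain
$$
\E\phi(\Wu+h_0)\le e^{K+C_u}\,\E\phi(\Wu)+C_uK^{-2}.
$$
This extends to indicators of Borel sets. Since $K$ is arbitrary, the law of $\Wu+h_0$ is absolutely continuous with respect to that of $\Wu$. The event $\{\lambda_\zeta(B_{1/8})>0\}$ has positive probability. On this event, the probability measure proportional to $e^{-\Wu-h_0}\lambda_\zeta$ gives to $B_{1/4}$ a mass which tends to $1$ as $u\to\infty$. This proves \eqref{eSupport}.

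Suppose now that $A:=\{L_X^*(t)\le(1-\e)t\text{ for all }t\ge t_0\}$ has positive probability. By Theorem \ref{tMain}, $L_X^*(t)/t\law\Theta(\pu)$ under $\P(\cdot\mid A)$. Then $\Theta(\pu)\le1-\e$ a.s., which contradicts \eqref{eSupport}. Hence the upper limit is a.s. equal to $1$. \qed

\subsection{Proof of Theorem \ref{tTail}}

The convergence follows from Theorem \ref{tMain} with $a_1=1/2$ and $a_2=1$.

We claim that $f_N$ converges weakly to the law of $Y_2-Y_1$. Let $g_0$ be bounded and continuous, and apply \eqref{eTransport} to $F(w)=G_N^w[g_0]$. Then
$$
F(\theta_yW)=\int g_0(y'-y)\,\pi_W\big(dy'\mid B(y,N)\big).
$$
Let $m\in\Pi(w)$, and let $\eta$ be as in \eqref{eAtom}. By \eqref{eAtom}, the measures $\pi_W(\cdot\mid B(y,N))$, $y\in NB(m,\eta)$, are uniformly within $o(1)$ of $\pi_W(\cdot\mid NB(m,1))$ in total variation. So is the image under $x\mapsto Nx$ of the restriction of $M_N$ to $B(m,\eta)$. With $\pi_{N,m}:=\pi_N(m,B(m,1))$, the right side of \eqref{eTransport} is therefore
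$$
E\sum_{m\in\Pi(w)}g(m)\iint g_0(y'-y)\,\pi_{N,m}(dy)\,\pi_{N,m}(dy')+o(1).
$$
The number of nonzero terms is bounded. We enumerate them measurably, and apply Proposition \ref{pZoom} to each one, under the law $P$ weighted by $g(m)$. The limit is $c_0\E g_0(Y_2-Y_1)$. Since $\gamma_N\int g(y/N)\lambda(dy)\to c_0$, the claim is proved. The upper bound of the theorem now follows from Lemma \ref{lTail}.

For the lower bound, let $N>2r\ge2$, and let $T_r$ be the $\lambda$-average of $W$ on $\{r\le|x|\le2r\}$. By Jensen's inequality, $G_N(|x|\ge r)\ge e^{-T_r}/Z_N$. Lemma \ref{lConseq}(iii) thus gives
$$
\mu_N\big(T_r\le vr^H-\log(2Z_N)\big)\le Cv,\qquad v>0.
$$
By Lemma \ref{lConseq}(ii), any limit law of $r^{-H}T_r$ under $\mu_N$, as $r\to\infty$ with $N>2r$, gives mass at most $Cv$ to $(-\infty,v)$ for every $v>0$. Such a law is carried by $(0,\infty)$ and has mean at least $1/(4C)$. Moreover $r^{-H}T_r$ is bounded in $L^2$, by Lemma \ref{lConseq}(i). Hence $\mu_N[T_r]\ge cr^H$ for all large $r$ and all $N>2r$.

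On the other hand, by \eqref{eMean}, \eqref{eGammaUp} and Lemma \ref{lTail}, for $0<\eta<1$,
$$
\mu_N[T_r]\le\int\min(|x|,2r)^{2H}f_N(dx)\le C(\eta r)^H+(2r)^{2H}f_N(|x|\ge\eta r).
$$
For a small fixed $\eta$, we get $f_N(|x|\ge\eta r)\ge cr^{-H}$. Letting $N\to\infty$ gives the lower bound for large $r$, and then for all $r\ge1$ by monotonicity. \qed

\section{Proof of Lemma \ref{lDyn}}\label{sDyn}

In this section $w$ is fixed, and constants may depend on it. We have $e^{-W(y)}=t^{-w(y/N)}$ and $N=t^{o(1)}$. We write $P^y_W$ for the law of the process started from $y$.

\subsection{The valleys}

Let $D(a)$ be the component of $0$ in $\{w<a\}$. By Lemma \ref{lGeneric}, we can choose $\e\in(0,1/2)$ such that no point of $D(5)$ has depth in $[1-\e,1+\e]$. Let $\Lambda$ be a closed cube whose interior contains $\overline{D(5)}$.

Let $D_i\subset D(5)$ be the component of $m_i$ in $\{w<w(m_i)+1+\e\}$. As $m_i$ has depth larger than $1+\e$, it is the only minimizer of $w$ on $D_i$. We choose the balls $O_i=\overline B(z_i,3\delta)$ with rational data, disjoint, not containing $0$, and such that
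$$
m_i\in B(z_i,\delta),\qquad O_i\subset D_i,\qquad w\le w(m_i)+\e/2\ \text{ on }O_i.
$$
Let $w_i$ be the continuous function equal to $w$ on $D_i$ and to $w(m_i)+1+\e$ elsewhere. We shall use the following two properties.
\begin{enumerate}
\item[(a)] Every $x\in D(2)$ is joined to some $m_i$ by a path in $\Lambda$ on which $w\le w(x)+1-\e$.
\item[(b)] Every $x$ in a cube containing $\Lambda$ is joined to $m_i$, within that cube, by a path on which $w_i\le w_i(x)+1-\e$.
\end{enumerate}
To prove them, let $O$ be the component of $x$ in $\{w<w(x)+1-\e\}$. It is open, bounded and path connected. The function $w$ attains its minimum over $O$ at a point $m'$, whose depth is at least $1-\e$.

In case (a), $O\subset D(3)$. So $m'$ has depth larger than $1+\e$, and it is one of the $m_i$.

In case (b), any path will do if $w_i(x)+1-\e\ge w(m_i)+1+\e$. Otherwise $x\in D_i$ and $O\subset D_i$, and again $m'$ has depth larger than $1+\e$. A point of $D_i$ other than $m_i$ has depth less than $1+\e$, because it is connected within $D_i$ to the lower point $m_i$. So $m'=m_i$.

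\subsection{Three estimates}

Let $u$ be $w$ or one of the $w_i$. For the process in the potential $N^Hu(\cdot/N)$, the reversible measure is $\pi^u(dy):=t^{-u(y/N)}\lambda(dy)$. The Dirichlet form is, according to the case,
$$
\mathcal E^u(f)=\frac12\int|\nabla f|^2d\pi^u\quad\text{or}\quad\mathcal E^u(f)=\frac12\sum_{\{y,y'\}:\,|y-y'|=1}t^{-[u(y/N)+u(y'/N)]/2}(f(y)-f(y'))^2.
$$
By uniform continuity, the weight $t^{-u(y/N)}$ changes by a factor $t^{o(1)}$ over bounded distances, uniformly for $|y|\le CN$.

\smallskip
\emph{A path inequality.} For a cube $q=y+[0,1)^d$, $y\in\Z^d$, let $f_q$ be the $\lambda$-average of $f$ on $q$. Suppose that $x$ is joined to $x'$, inside a fixed bounded set, by a path on which $u\le u(x)+1-\e$. Let $q\ni Nx$ and $q'\ni Nx'$. Then
\begin{equation}\label{ePath}
\int_q(f-f_{q'})^2d\pi^u\le t^{1-\e+o(1)}\mathcal E^u(f),
\end{equation}
uniformly in $x$, $x'$ and $f$. Indeed, $q$ and $q'$ are joined by a self-avoiding chain of at most $CN^d$ cubes, consecutive cubes sharing a face, which stays within bounded distance of the dilated path. For two consecutive cubes, the squared difference of the averages of $f$ is at most $t^{u(x)+1-\e+o(1)}\mathcal E^u(f)$. This is immediate for the walk. For the diffusion it follows from the Poincar\'e inequality on the union of the two cubes. In the same way, $\int_q(f-f_q)^2d\pi^u\le t^{o(1)}\mathcal E^u(f)$. Since $\pi^u(q)=t^{-u(x)+o(1)}$, summation along the chain gives \eqref{ePath}.

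\smallskip
\emph{A mean value inequality.} Let $v$ solve the heat equation of the process in $(s-1,s+1)\times B(y,1)$, where $y\in\X$ and $|y|\le CN$. Then
\begin{equation}\label{eMoser}
v(s,y)^2\le t^{u(y/N)+o(1)}\sup_{|s'-s|<1}\int_{B(y,1)}v(s',\cdot)^2d\pi^u.
\end{equation}
This is trivial for the walk. For the diffusion it follows from the next fact, applied with $U=N^Hu((y+\cdot)/N)$, whose oscillation on $B_1$ is $o(\log t)$.

\begin{fact}[Moser \cite{Mos}; see also Sturm \cite{Stu}]
Let $U$ be bounded on $B_1$, and let $v$ be a continuous weak solution of $\partial_sv=\frac12e^U\operatorname{div}(e^{-U}\nabla v)$ in $(-1,1)\times B_1$. Then, with $C$ depending only on $d$,
$$
v(0,0)^2\le Ce^{C(\sup U-\inf U)}\int_{-1}^1\int_{B_1}v^2\,dx\,ds.
$$
\end{fact}

\emph{An escape estimate.} Let $D$ be a bounded open set with $w=a$ on $\partial D$. Let $\tau_D$ be the hitting time of $\Sigma:=\{y\in\X:\operatorname{dist}(y,N\partial D)\le2\}$. Uniformly for $y/N$ in a compact subset of $D$,
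\begin{equation}\label{eEscape}
P_W^y(\tau_D\le t)^2\le t^{1+w(y/N)-a+o(1)}.
\end{equation}
Indeed, $v(y):=E_W^y[e^{-\tau_D/t}]$ minimizes $\mathcal E^w(f)+t^{-1}\int f^2d\pi^w$ among functions $f$ with $f\ge1$ on $\Sigma$ (see \cite[Sections 2.1 and 4.2]{FOT}). The choice $f=(1-\operatorname{dist}(\cdot,\Sigma))^+$ gives $\int v^2d\pi^w\le t^{1-a+o(1)}$. The function $e^{s/t}v(y)$ solves the heat equation outside $\Sigma$, and $P_W^y(\tau_D\le t)\le e\,v(y)$. So \eqref{eEscape} follows from \eqref{eMoser}.

\subsection{End of the proof}

Put $s_0:=t^{1-\e/2}$. We first show that
\begin{equation}\label{eHit}
P_W(\tau\le s_0)\to1 .
\end{equation}
Kill $X$ when it leaves $\mathcal U:=N\big(D(2)\setminus\bigcup_iO_i\big)$. A function $f$ in the Dirichlet space of the killed process, extended by $0$, vanishes on the cubes containing the points $Nm_i$. We sum \eqref{ePath} over the cubes that meet $\mathcal U$, using (a). This gives $\int f^2d\pi^w\le t^{1-\e+o(1)}\mathcal E^w(f)$. Let $v(s,y)$ be the probability of survival up to time $s$ from $y$. Since $\pi^w(\mathcal U)\le t^C$,
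$$
\|v(s,\cdot)\|_{L^2(\pi^w)}\le t^C\exp\big(-s\,t^{-1+\e-o(1)}\big).
$$
By \eqref{eMoser}, $v(s_0,0)\to0$. By \eqref{eEscape} with $D=D(2)$, $a=2$ and $y=0$, the probability of leaving $ND(2)$ before time $t$ also tends to $0$. This proves \eqref{eHit}.

We now restart the process from a point $y\in NO_i\cap\X$. By \eqref{eEscape} with $D=D_i$,
\begin{equation}\label{eStay}
P_W^y(\tau_{D_i}\le t)\le t^{-\e/4+o(1)},
\end{equation}
uniformly in $y$. Form a torus by identifying opposite faces of a cube with integer vertices and side $O(N)$ which contains $N\Lambda$. This is compatible with $w_i$, which is constant outside $D_i$. Let $X'$ be the process on this torus in the potential $N^Hw_i(\cdot/N)$, and let $\pi'$ be its invariant probability. The processes $X$ and $X'$ started from $y$ can be coupled so as to agree up to time $\tau_{D_i}$. By \eqref{eStay}, they agree on $[0,t]$ with probability $1-o(1)$.

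Summing \eqref{ePath} over all cubes of the torus and using (b), we see that the spectral gap of $X'$ is at least $t^{-1+\e-o(1)}$. For $|g|\le1$, we apply \eqref{eMoser} to $v(s,y')=E^{y'}[g(X'(s))]-\pi'[g]$. This gives
\begin{equation}\label{eMix}
\sup_{s\ge s_0}\sup_{y'}\big\|P^{y'}(X'(s)\in\cdot)-\pi'\big\|_{TV}\le t^C\exp\big(-t^{\e/2-o(1)}\big)\to0 .
\end{equation}
The point $m_i$ is the only minimizer of $w_i$. So, as in \eqref{eLaplace}, $\pi'$ concentrates within distance $o(N)$ of $Nm_i$, and its image under $y\mapsto y-Nm_i$ is within $o(1)$ of $\pi_{N,i}$ in total variation.

We apply the strong Markov property at $\tau$, on the event $\{\tau\le s_0,\ J=i\}$. For large $t$, the times $\tau,a_1t,\dots,a_kt$ are separated by at least $s_0$. By the coupling and \eqref{eMix}, the conditional law of $(X(a_jt)-Nm_i)_{j\le k}$ is within $o(1)$ of $\pi_{N,i}^{\otimes k}$ in total variation. The same argument at time $t$ shows that $X(t)/N\to m_i$ in probability. The points of depth at least $\log t$ for $W$ are the dilates by $N$ of the points of depth at least $1$ for $w$, and these are locally finite. So $b_t=Nm_i$ with probability $1-o(1)$. Together with \eqref{eHit}, this proves (i) and (iii).

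Finally, \eqref{eMix} and the Markov property give, for $|g|\le1$ and uniformly in the starting point,
$$
E\Big[\Big(\frac1t\int_0^t\big(g(X'(s))-\pi'[g]\big)ds\Big)^2\Big]\le\frac{Cs_0}t+o(1)\to0 .
$$
Shifting the time interval by $\tau\le s_0$ changes the average by $O(s_0/t)$. This proves (ii), and Lemma \ref{lDyn} is proved. \qed

\smallskip
The estimates of this section apply to the process defined only up to its lifetime. They show that the lifetime exceeds $t$ with $\P$-probability tending to $1$ as $t\to\infty$. It is thus a.s. infinite, as stated in the introduction.

\end{document}
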